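\documentclass[12pt,reqno,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbK}{{\mathbb K}}
\newcommand{\bbL}{{\mathbb L}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fc}{{\mathfrak c}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}

\title{Degree growth of birational maps\\ with zero algebraic entropy in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\bf Abstract.} A birational map of the plane with zero algebraic entropy has bounded, linear or quadratic degree growth. We prove the corresponding theorem in dimension three: the degree of the $n$-th iterate lies between two positive multiples of $n^k$, with $k\in\{0,1,2,3,4\}$. This answers a question of Hasselblatt and Propp for birational maps of threefolds. The theorem also holds for non-autonomous third order systems with coefficients in any difference field of characteristic zero, and it assumes neither singularity confinement nor the existence of integrals. It comes with a classification. Every such system is a pseudo-automorphism of a projective threefold, or is linearisable over a system of lower order, or preserves a pencil of generalised Halphen surfaces. The last class contains the 3D Painlev\'e maps of Alonso and Suris.

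\section{Introduction}
\label{sect intro}

In \cite{ASW,AS}, discrete Painlev\'e equations were realised as autonomous birational maps of a threefold swept out by a pencil of quadrics. This leads to a basic question: which integrable birational maps exist in dimension three? Following Bellon and Viallet \cite{BV}, we take integrability to mean that the algebraic entropy $\lim n^{-1}\log\deg f^n$ vanishes.

In dimension two, the answer is due to Gizatullin \cite{Giz} and to Diller and Favre \cite{DF}. The degrees are bounded, linear or quadratic. In the linear case the map preserves a pencil of rational curves, and in the other cases it is an automorphism of a suitable surface. Among non-autonomous systems, the discrete Painlev\'e equations of Sakai \cite{Sakai} have quadratic growth \cite{Tak}. Mase \cite{Mase} proved a converse for equations which possess a space of initial conditions.

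In higher dimensions, the degrees have been computed for many individual maps, and new rates such as $n^3$ appear \cite{ASWdeg,Des,GG,V}. Hasselblatt and Propp \cite[Questions 9.5, 9.6]{HP} asked two general questions. Can a degree sequence be subexponential but superpolynomial? If it is polynomially bounded, must it grow like an integer power of $n$? The first question was recently settled by the exponential-polynomial upper bound of Hu \cite{Hu}, which builds on \cite{HJ}. For automorphisms, the second one reduces to linear algebra, and on threefolds the exponent is $0$, $2$ or $4$ \cite{LB}. For birational maps there are lower bounds on unbounded degree sequences \cite{U,CX}, but to our knowledge the question has been open in every dimension $\ge 3$. We answer it in dimension three.
\smallskip

Let $\bbK$ be an algebraically closed field of characteristic zero with an automorphism $\sigma$. A \emph{birational system} on a projective variety $X$ over $\bbK$ is an automorphism $\varphi$ of $\bbK(X)$ extending $\sigma$. We write $f$ for the corresponding semilinear birational map of $X$ (a twisted map in the language of \cite{AX}). For $\sigma={\rm id}$, this is an ordinary birational map. For $X=\bbP^3$ and $\varphi(x)=F(x)$, the vector $\varphi^n(x)$ is the $n$-th term of the non-autonomous recurrence $x_{n+1}=F^{\sigma^n}(x_n)$, regarded as a function of $x_0=x$.

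\begin{theorem}\label{th main}
Let $f$ be a birational system of dimension three with zero algebraic entropy. Then there are $k\in\{0,1,2,3,4\}$ and $C>0$ such that
$$
C^{-1}n^k\le\deg f^n\le Cn^k\qquad\text{for all }n\ge 1.
$$
Moreover, after a birational change of variables, $f$ has one of the following types.
\begin{itemize}
\item[{\rm (A)}] \emph{Confined:} $f$ is a pseudo-automorphism, that is, an isomorphism in codimension one, of a $\bbQ$-factorial projective threefold. Here $k\in\{0,2,4\}$.
\item[{\rm (B)}] \emph{Linearisable:} $f$ preserves a fibration over a curve or a surface, and acts by projective linear transformations on a projective embedding of the generic fibre. Here $k\in\{0,1,2,3\}$.
\item[{\rm (C)}] \emph{Pencil of generalised Halphen surfaces:} $f$ preserves a fibration over a curve. The generic fibre $S$ is a smooth, geometrically rational surface with $-K_S$ nef and $K_S^2=0$. The action of $f$ on $S$ is biregular and has infinite order on $\Pic S$. Here $k\in\{2,3\}$.
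\end{itemize}
All five values of $k$ occur for autonomous birational maps of $\bbP^3$ over $\bbC$.
\end{theorem}

The three types overlap. The theorem implies that a third order system with zero entropy has a space of initial conditions unless it can be reduced to lower order. The ingredients of the proof are the following.
\begin{itemize}
\item \emph{Almost invariant polarisations.} These are weighted sums of the pull-backs of an ample class. Such sums were used in \cite{DaF} to construct eigenclasses.
\item \emph{Rational curves of almost minimal degree.} The quotient by these curves, in the spirit of Campana and Koll\'ar--Miyaoka--Mori \cite{Kol}, is either an invariant fibration or a point.
\item \emph{Boundedness.} If the quotient is a point, theorems of Birkar bound the Picard numbers of a long chain of minimal models. Two consecutive models then have the same divisors, and this is singularity confinement. Boundedness of Fano varieties was applied to finite groups of birational maps in \cite{PS}.
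\item \emph{Orbits of valuations.} If there is an invariant fibration, we obtain the exact growth by following divisors along their orbits, as in Halburd's method \cite{Hal}.
\end{itemize}

Section \ref{sect gen} fixes the notation. Section \ref{sect pol} constructs the polarisations, and Section \ref{sect conf} proves the classification. In Sections \ref{sect A}--\ref{sect C} we determine the growth for the three types. Examples for all exponents are given at the end of Section \ref{sect C}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{General scheme}
\label{sect gen}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We write $u_n\lesssim v_n$ if $u_n\le Cv_n$ with $C$ independent of $n$, and $u_n\asymp v_n$ if also $v_n\lesssim u_n$. Throughout, $f$ has zero entropy and $d=\dim X\le 3$.

\paragraph{Divisor classes.} A \emph{class} is the numerical class of a $\bbQ$-Cartier divisor on a projective birational model of $X$, identified with its pull-backs to higher models. The notation $M\le M'$ means that $M'-M$ is pseudo-effective. The operator $f^*$ acts on classes. It preserves intersection numbers and all positivity properties, since these are invariant under semilinear isomorphisms. For $N$ nef and $H$ nef and big, Siu's inequality \cite[Theorem 2.2.15]{Laz} reads
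\begin{equation}\label{Siu}
N\le d\,\frac{N\cdot H^{d-1}}{H^d}\,H.
\end{equation}
We take $X$ smooth, fix a very ample $H$, and put
$$
L_n=(f^n)^*H,\qquad \deg f^n=L_n\cdot H^{d-1}.
$$

\paragraph{Heights.} For a non-zero vector or matrix $u$ with entries $u_i\in\bbK(X)$ and a valuation $v$, put
$$
|u|_v=\max_i\big(-v(u_i)\big),\qquad h(u)=\sum_E \deg(E)\,|u|_E,
$$
where $E$ runs over the prime divisors of $X$ and $\deg E=E\cdot H^{d-1}$. This is the Weil height over $\bbK(X)$. It does not change when $u$ is rescaled, and $\deg f^n=h(\varphi^nx)$ for the homogeneous coordinates $x$ given by $H$.

We use its standard properties. One has $h(uu')\le h(u)+h(u')$. A quantity obtained from $u^{(1)},\ldots,u^{(m)}$ by algebraic operations of bounded degree has height $\lesssim 1+\sum h(u^{(i)})$. By \eqref{Siu}, heights change only by bounded factors if we change the model or the polarisation, or pass to a finitely generated extension field.

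It follows that the order of growth of $\deg f^n$ is unaffected by passing to an iterate, or to a finite extension to which $\varphi$ extends. If $f$ preserves a fibration, then the degrees of the systems induced on the base and on the generic fibre are $\lesssim\deg f^n$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of almost invariant polarisations}
\label{sect pol}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{lemma}\label{lem chain}
For every $J\ge1$ and $\tau>0$ there are big semi-ample classes $M_0,\ldots,M_J$ such that $M_{j+1}-M_j$ and $M_{j+1}-f^*M_j$ are semi-ample for all $j<J$, and $M_J\le(1+\tau)M_0$.
\end{lemma}
{\bf Proof.} Choose a rational $q<1$ with $q^{-J}\le1+\tau/2$, and put
$$
M_j=q^{-j}\sum_{i=0}^{n_0+j}q^iL_i.
$$
Both differences are non-negative combinations of the $L_i$. Further,
$$
M_J-q^{-J}M_0=\sum_{i=n_0+1}^{n_0+J}q^{i-J}L_i.
$$
Since $q^i\deg f^i\to0$, inequality \eqref{Siu} shows that this is $\le(\tau/2)L_0\le(\tau/2)M_0$ for large $n_0$. $\blacksquare$
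\smallskip

Suppose that $X$ is uniruled. A \emph{covering curve} is a general member of a family of rational curves which dominates $X$. We intersect it with a class by taking its strict transform on a suitable model. Pseudo-effective classes have non-negative degree on a covering curve $C$, and $K_W\cdot C\le-2$ on every smooth model $W$ \cite[II.3]{Kol}. We rescale all $M_j$ by one positive real factor so that
\begin{equation}\label{norm}
\inf\{M_0\cdot C:\ C\text{ a covering curve}\}=1.
\end{equation}
Accordingly, real coefficients are allowed from now on.

\begin{lemma}\label{lem curves}
Let $J\ge3$. Then one of the following holds.
\begin{itemize}
\item[{\rm (i)}] The system $f$ preserves a fibration over a base of positive dimension, whose general fibres are rational curves or rational surfaces.
\item[{\rm (ii)}] For every non-constant rational map from $X$, there is a covering curve $C$ not contracted by it with $M_0\cdot C\le(1+\tau)^2$.
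\end{itemize}
\end{lemma}
{\bf Proof.} Let $F_j\subset\bbK(X)$ be the field of functions which are constant along all covering curves with $M_j\cdot C\le(1+\tau)^2$. It is algebraically closed in $\bbK(X)$. Such curves exist by \eqref{norm} and Lemma \ref{lem chain}, so $F_j\ne\bbK(X)$.

The inequalities $M_j\le M_{j+1}$ and $f^*M_j\le M_{j+1}$ give $F_j\subset F_{j+1}$ and $\varphi(F_j)\subset F_{j+1}$. The transcendence degrees lie in $\{0,1,2\}$, so $F_j=F_{j+1}$ for some $j\le2$. Then $\varphi(F_j)=F_j$.

If $F_j=\bbK$, then $F_0=\bbK$, which is (ii). Otherwise $F_j$ defines an invariant fibration with uniruled fibres. These cannot be irrational ruled surfaces. Indeed, all covering curves in such fibres would be rulings, and the functions constant along the rulings form a field larger than $F_j$. Thus (i) holds. $\blacksquare$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Singularity confinement}
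\label{sect conf}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{theorem}\label{th conf}
A birational system of dimension two or three with zero entropy is either a pseudo-automorphism of a $\bbQ$-factorial projective model, or preserves a fibration as in Lemma \ref{lem curves}\,{\rm (i)}.
\end{theorem}

\paragraph{Bounded pairs.} We use the minimal model program (MMP) as in \cite{KM,BCHM}. A pair is \emph{$\varepsilon$-lc} if all its log discrepancies are $\ge\varepsilon$. We also need the following three results.
\begin{itemize}
\item[(I)] \cite[Theorem 1.8]{B2}. Let $(Y,\Delta)$ be a projective $\varepsilon$-lc pair of dimension $d$, and let $A$ be very ample with $A^d\le r$ and $\Delta\le A$. There is $t=t(d,r,\varepsilon)>0$ such that $(Y,\Delta+tD)$ is log canonical for every effective $\mathbb R$-Cartier divisor $D\le A$.

\item[(II)] \cite[Theorems 1.2, 1.3]{B3}. Fix $d,r,\varepsilon$. Consider projective $\varepsilon$-lc pairs $(Y,\Delta)$ of dimension $d$ with a contraction $\pi:Y\to Z$ such that $K_Y+\Delta\sim_{\mathbb R}\pi^*L$ and $-K_Y$ is big over $Z$. Assume that $Z$ carries a very ample $A_Z$ with $A_Z^{\dim Z}\le r$ and $A_Z-L$ ample. Then the varieties $Y$, together with the components of $\Delta$ of coefficient $\ge1/2$, form a log bounded family. Here $Z$ may be a point, and $\pi$ may be birational.

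\item[(III)] Let $\pi:Y\to Z$ be a Mori fibre space, with $Y$ a terminal $\bbQ$-factorial threefold and $Z$ a surface. Then $Z$ has Du Val singularities \cite[Theorem 1.2.7]{MP}. Suppose that $(Y,\Delta)$ is $\frac12$-lc and $K_Y+\Delta\sim_{\mathbb R}\pi^*L$. Then for every ample $\bbQ$-divisor $A'$ on $Z$ there is a big boundary $\Theta$ with $K_Z+\Theta\sim_{\mathbb R}L+A'$ such that $(Z,\Theta)$ is $\varepsilon_0$-lc, where $\varepsilon_0>0$ is an absolute constant \cite[Corollary 1.7]{B1}, \cite[Theorem 1.1]{B4}.
\end{itemize}

\begin{definition}
A $\bbQ$-factorial projective pair $(Y,\Delta)$ of dimension $d\le3$ is \emph{$r$-bounded by $A$} if it is $(1/r)$-lc, its Picard number is $\rho(Y)\le r$, and $A$ is a very ample divisor such that $A^d\le r$, $\Delta\le A$, and $A-K_Y-\Delta$ is ample.
\end{definition}

\begin{lemma}\label{lem bounded}
There are positive $t,c,r'$, depending only on $r$, with the following properties.
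\begin{itemize}
\item[{\rm (a)}] If $(Y,\Delta)$ is $r$-bounded by $A$ and $D\le A$ is effective, then $(Y,\Delta+tD)$ is $\frac1{2r}$-lc and $cA-D$ is ample.
\item[{\rm (b)}] A $\bbQ$-factorial pair as in {\rm (II)} with $\varepsilon=1/r$ is $r'$-bounded.
\item[{\rm (c)}] Let $(Y,\Delta)$ be $r$-bounded by $A$, and let $N\le tA$ be effective. Let $\mu:Y'\to Y$ be birational, with $Y'$ projective and $\bbQ$-factorial. If $\mu^*(K_Y+\Delta+N)=K_{Y'}+\Delta'$ with $\Delta'$ effective, then $(Y',\Delta')$ is $r'$-bounded.
\end{itemize}
\end{lemma}
{\bf Proof.} (a) The first claim follows from (I) after halving $t$. The big class $A-D/2$ has an effective representative $P\le A$. The pair $(Y,\Delta+tP)$ is klt, so $K_Y+\Delta+tP+7A$ is ample by the cone theorem. Adding $A-K_Y-\Delta$, we see that $(8+t)A-tD/2$ is ample.

(b) Add to $\Delta$ one half of a general member $P\in|\pi^*A_Z|$, and apply (II) with $2A_Z$. This bounds $\rho(Y)$ and gives a very ample $H_Y$ with $H_Y^d$ and $P\cdot H_Y^{d-1}$ bounded. Put $A=(d+1)H_Y+P$. Then $A^d$ is bounded by \eqref{Siu}, and $A-K_Y-\Delta\equiv(d+1)H_Y+\pi^*(A_Z-L)$ is ample. Since $K_Y+(d+1)H_Y$ is pseudo-effective, we also have $\Delta\le A$.

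(c) By (a), the pair $(Y',\Delta')$ is $\frac1{2r}$-lc and $(1+tc)A-(K_Y+\Delta+N)$ is ample. Apply (b) to $\mu$. $\blacksquare$

\paragraph{Proof of Theorem \ref{th conf}.} If $X$ is not uniruled, it has a minimal model, and birational maps between minimal models are isomorphisms in codimension one. So let $X$ be uniruled, and assume that there is no fibration as in Lemma \ref{lem curves}\,(i). Below, $r_1,\ldots,r_4$ are absolute constants, independent of $\tau$ and $J$. We take $\tau\le1/4$ smaller than finitely many absolute thresholds, and an integer $J\ge\max(3,r_4)$.
\smallskip

\emph{Step 1: a Mori fibre space.} Let $W$ be a smooth model on which all $M_j$ are defined. Put $M=M_0+A_0$, where $A_0\le\tau M_0$ is ample on $W$. The $K_W$-MMP with scaling of $M$ ends with a terminal Mori fibre space $\pi:Y\to Z$ and a number $t_0>0$ such that $K_Y+t_0M_Y\sim_{\mathbb R}\pi^*L$, with $L$ nef. All steps are $(K_W+t_0M)$-non-positive, so
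\begin{equation}\label{L bound}
\pi^*L\le K_W+t_0M.
\end{equation}
Let $\Delta$ be the image on $Y$ of a general representative of $t_0M$ with small coefficients. Then $(Y,\Delta)$ is $\frac12$-lc.

A general fibre of $\pi$ is covered by rational curves with $-K_Y\cdot C\le6$ \cite{MM}, and with $-K_Y\cdot C=2$ if the fibres are curves. By the negativity lemma, $t_0M\cdot C\le t_0M_Y\cdot C=-K_Y\cdot C$. Hence \eqref{norm} gives $t_0\le6$, and $t_0\le2$ if the fibres are curves.

The curves of Lemma \ref{lem curves}\,(ii) satisfy $M\cdot C\le(1+\tau)^3\le1+4\tau$. For them, \eqref{L bound} gives
\begin{equation}\label{small}
\pi^*L\cdot C\le t_0(1+4\tau)-2.
\end{equation}

\emph{Step 2: the pair $(Y,\Delta)$ is $r_3$-bounded.} If $Z$ is a point, this is Lemma \ref{lem bounded}\,(b). If $Z$ is a curve, one of the above curves dominates it. Then $Z=\bbP^1$ and $\deg L\le10$, and the same lemma applies.

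Let $Z$ be a surface. Take $\Theta$ from (III), with $\pi^*A'\le(\tau/2)M_0$. For a curve $C$ as above which is not contracted by $\pi$, put $\Gamma=\pi_*C$. As $Z$ is Du Val and $t_0\le2$, inequality \eqref{small} yields
$$
-K_Z\cdot\Gamma\ge2,\qquad (K_Z+\Theta)\cdot\Gamma\le9\tau.
$$
Let $s\in(0,1)$ be the least number such that $K_Z+s\Theta$ is pseudo-effective. Intersecting with $\Gamma$, we find $(1-s)/s\le5\tau$.

Let $\mu:Z\to Z'$ be a minimal model of $(Z,s\Theta)$, and let $\Theta'=\mu_*\Theta$. The divisor $K_{Z'}+s\Theta'$ is semi-ample and not big. It is therefore pulled back from a point or from a curve. In the latter case, choose $C$ dominating this curve. This shows that the curve is $\bbP^1$ and that the divisor on it has degree $\le9\tau<3$. Since $\Theta'$ is big, Lemma \ref{lem bounded}\,(b) shows that $(Z',s\Theta')$ is $r_1$-bounded, by a divisor $A$ say.

We have $(1-s)\Theta'\le5\tau A$. As $K_Z+\Theta$ is ample, the negativity lemma gives $\mu^*(K_{Z'}+\Theta')=K_Z+\Theta+G$ with $G$ effective. For small $\tau$, Lemma \ref{lem bounded}\,(c) shows that $(Z,\Theta+G)$ is $r_2$-bounded, by a divisor $A_Z$ say. Then $K_Z+\Theta\le A_Z$. By Lemma \ref{lem bounded}\,(a), the divisor $cA_Z-K_Z-\Theta$ is ample, hence so is $cA_Z-L$. Now Lemma \ref{lem bounded}\,(b) applies to $\pi$.
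\smallskip

\emph{Step 3: a chain of minimal models.} Put $t_1=(1+2\tau)t_0$. By \eqref{L bound}, the classes $K_W+t_1M_j$ are big. The class $N=t_1M_J-t_0M_0$ is semi-ample, and $N\le4\tau t_0M$. Let $N_Y\le4\tau\Delta$ be the image on $Y$ of an effective representative of $N$.

For small $\tau$, the pair $(Y,\Delta+N_Y)$ is klt by Lemma \ref{lem bounded}\,(a). Let $Y'\to Y$ be a $\bbQ$-factorial model which extracts exactly the exceptional divisors of log discrepancy $\le1$ for this pair \cite[Corollary 1.4.3]{BCHM}. By Lemma \ref{lem bounded}\,(c), we have $\rho(Y')\le r_4$. Replace $W$ by a smooth model which also dominates $Y'$ and carries all $f^*M_j$.

For a big semi-ample class $P$ on $W$ with $K_W+P$ big, let $\cP(P)$ be the set of prime divisors $E\subset W$ with
$$
\inf\{{\rm mult}_E\,D:\ D\text{ effective},\ D\equiv K_W+P\}=0.
$$
As a set of valuations, $\cP(P)$ does not depend on $W$, because every further exceptional divisor enters the canonical class with a positive coefficient. It consists of the prime divisors of any log terminal model of $(W,\Delta_P)$, where $\Delta_P$ is a general representative of $P$. Such models exist and are $\bbQ$-factorial \cite{BCHM}. Adding a nef class to $P$ can only enlarge $\cP(P)$.

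Let $Y_j$ be such a model for $P=t_1M_j$, and let $E\subset W$ be exceptional over $Y'$. The class $K_W+t_0M+N$ is the pull-back of $K_Y+\Delta+N_Y$ plus a divisor exceptional over $Y$, in which $E$ has a positive coefficient. Every effective representative contains $E$ with at least this coefficient, so $E\notin\cP(t_0M+N)$. Since $t_0M+N-t_1M_j$ is nef, also $E\notin\cP(t_1M_j)$. Therefore
$$
1\le\rho(Y_0)\le\rho(Y_1)\le\ldots\le\rho(Y_J)\le\rho(Y')\le r_4.
$$
It follows that $\cP(t_1M_j)=\cP(t_1M_{j+1})$ for some $j$. By Lemma \ref{lem chain},
$$
f^{-1}\cP(t_1M_j)=\cP(t_1f^*M_j)\subset\cP(t_1M_{j+1})=\cP(t_1M_j).
$$
Thus $f^{-1}$ contracts no divisor of $Y_j$. Source and target have the same Picard number, so $f$ contracts none either. $\blacksquare$

\paragraph{Reduction to the three types.} Let $d=3$. By Theorem \ref{th conf}, either $f$ has type (A) or there is an invariant fibration with rational fibres. If these are curves, the anticanonical embedding of the generic fibre shows that $f$ has type (B).

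Suppose that the base is a curve $B$, and put $\bbL=\bbK(B)$. Extend $\varphi|_{\bbL}$ to $\overline\bbL$, and apply Theorem \ref{th conf} to the geometric generic fibre, with $H$ defined over $\bbL$. The fields $F_j$ and the sets $\cP(t_1M_j)$ are Galois invariant, so the resulting fibration or model descends to $\bbL$. A fibration again gives type (B). A pseudo-automorphism of a normal projective surface is biregular and lifts to the minimal resolution $S$. Let $T$ be the induced isometry of $\Pic S$. If $T$ has finite order, an invariant very ample class gives type (B).

If $T$ has infinite order, we argue as in \cite{Giz}. The lattice $\Pic S$ is Lorentzian and $T$ has spectral radius one. Hence a power $T_1$ of $T$ satisfies $(T_1-1)^3=0$, and $\theta=(T_1-1)^2H$ is a non-zero, $T$-invariant nef class with $\theta^2=K_S\cdot\theta=0$.

Two geometric $(-1)$-curves orthogonal to $\theta$ cannot meet: their sum would be proportional to $\theta$ by the Hodge index theorem, contrary to $K_S\cdot\theta=0$. We can therefore contract all of them, equivariantly and over $\bbL$, and repeat until none is left. Then $K_S+a\theta$ is nef for large $a$ by the cone theorem. So $K_S^2\ge0$, and by the Hodge index theorem $K_S$ is a multiple of $\theta$. The multiple is negative since $S$ is geometrically rational. This is type (C).

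%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From a confined system to the exponents $0$, $2$, $4$}
\label{sect A}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{theorem}\label{th A}
For a system of type {\rm (A)}, one has $\deg f^n\asymp n^k$ with $k\in\{0,2,4\}$.
\end{theorem}
{\bf Proof.} A pseudo-automorphism acts functorially on the lattice of numerical classes of Weil divisors. Zero entropy means that the spectral radius is one. By Kronecker's theorem, an iterate acts unipotently. For this iterate, $\deg f^n$ is a polynomial in $n$. It is positive for all $n\in\bbZ$, so its degree $k$ is even.

It remains to see that $k\le4$. Bounds of this kind are derived from the Hodge index theorem in \cite{HJ,Hu}. We include a short argument which covers non-autonomous systems. For nef classes $P,N_1,\ldots,N_4$, put $x_{ij}=P\cdot N_i\cdot N_j$. The matrix $(x_{ij})$ has at most one positive eigenvalue, and this persists when its diagonal is replaced by zeros. The new determinant is therefore $\le0$. By Heron's formula, this gives Ptolemy's inequality
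$$
\sqrt{x_{13}x_{24}}\le\sqrt{x_{12}x_{34}}+\sqrt{x_{14}x_{23}}.
$$
Define positive numbers $a_m,b_m$ by
$$
a_m^2=\frac{L_0\cdot L_1\cdot L_{m+2}}{L_0\cdot L_1\cdot L_2},\qquad
b_m^2=\frac{L_0\cdot L_{m+1}\cdot L_{m+2}}{L_0\cdot L_1\cdot L_2}.
$$
Apply the inequality to $(L_1;L_0,L_2,L_{m+2},L_{m+3})$ and to $(L_{m+2};L_0,L_1,L_{m+1},L_{m+3})$. Intersection numbers are invariant under a common shift of the indices, so
$$
a_m^2\le a_{m-1}a_{m+1}+b_m,\qquad b_m^2\le b_{m-1}b_{m+1}+a_m.
$$
Thus $c_m=\max(a_m,b_m)$ satisfies $c_0=1$ and $c_m^2\le c_{m-1}c_{m+1}+c_m$. It grows subexponentially by \eqref{Siu}. For $\epsilon>0$, the sequence
$$
s_m=\frac{\sinh(m+1)\epsilon\,\sinh(m+2)\epsilon}{\sinh\epsilon\,\sinh2\epsilon}
$$
satisfies $s_0=1$ and $s_m^2=s_{m-1}s_{m+1}+s_m$, and $c_m/s_m\to0$. If $\alpha=\max c_m/s_m$ exceeded $1$, we would have $\alpha^2s_m^2\le\alpha^2s_{m-1}s_{m+1}+\alpha s_m$ at a maximum point, which forces $\alpha\le1$. Letting $\epsilon\to0$, we get $c_m\le\binom{m+2}{2}$. Since $L_0\le CL_1$, it follows that $\deg f^n\lesssim n^4$. $\blacksquare$

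%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From a linearisable system to the exponents $0$, $1$, $2$, $3$}
\label{sect B}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{theorem}\label{th B}
For a system of type {\rm (B)}, one has $\deg f^n\asymp n^k$ with $k\in\{0,1,2,3\}$. If the base is a curve, then $k\in\{0,1\}$, and this holds also for $d=2$.
\end{theorem}
The proof occupies this section. We pass to iterates whenever convenient.

\paragraph{Reduction to a cocycle.} Let $g$ be the induced system on the base $Y$. We may assume that the generic fibre spans $\bbP^{p-1}$. If $z$ is the column of homogeneous coordinates, then $\varphi(z)$ is proportional to $\Phi z$ for some $\Phi\in GL_p(\bbK(Y))$. Hence $\varphi^n(z)$ is proportional to $\Phi_nz$, where
$$
\Phi_n=\varphi^{n-1}(\Phi)\cdots\varphi(\Phi)\,\Phi.
$$
We claim that
\begin{equation}\label{cocycle}
\deg f^n\asymp\deg g^n+h(\Phi_n).
\end{equation}
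Only $h(\Phi_n)\lesssim\deg f^n$ needs an argument. Any $p+1$ independent generic points of the generic fibre form a projective frame. Their images under $\Phi_n$ have height $\lesssim\deg f^n$, and they determine $\Phi_n$ up to a scalar.

After a Veronese embedding, we can replace $\Phi$ by $(\det\Phi)^{-1}{\rm Sym}^p\Phi$, which multiplies $h(\Phi_n)$ by $p$. So we assume $\det\Phi=1$. Then $|\Phi_n|_v\ge0$ for every valuation $v$, with equality exactly when $\Phi_n$ is invertible over the valuation ring. The semilinear operator $\cT w=\varphi(w)\Phi$ on row vectors satisfies $\cT^nw=\varphi^n(w)\Phi_n$.

\paragraph{Contribution of one orbit.} There are two kinds of orbits.

\begin{lemma}\label{lem orbit}
{\rm (a)} Let $v$ be a discrete valuation with $v\circ\varphi=v$ and with a uniformiser $t$. Then $|\Phi_n|_v=cn+O(1)$, with $c\ge0$ rational. If $c$ is an integer, then $t^c\cT$ maps some lattice into itself and is not nilpotent on its reduction modulo $t$.

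{\rm (b)} Let $D_j=g^{-j}(D_0)$, $j\in\bbZ$, be distinct prime divisors of $Y$, numbered so that $|\Phi|_{D_j}=0$ for $j\notin[0,m]$. Put $c=|\Phi_{m+1}|_{D_m}$. Then $|\Phi_n|_{D_j}$ is uniformly bounded, equals $c$ for $m\le j<n$, and vanishes for $j\notin[0,n+m)$.
\end{lemma}
{\bf Proof.} (a) This is the Newton polygon argument. For a basis vector $e$, take the shortest relation $\cT^le=\sum_{i<l}a_i\cT^ie$, and put $c_e=\max_i\big(-v(a_i)/(l-i)\big)$. Define
$$
\Big\|\sum_{i<l}b_i\cT^ie\Big\|=\max_i\big(ic_e-v(b_i)\big).
$$
Then $\|\cT^ne\|-nc_e$ is non-increasing and vanishes for $n<l$. Suppose that it first becomes negative at $n_1$. Let $i$ be the least index attaining $c_e$, and apply $\cT^{n_1-1-i}$ to the relation. The $i$-th term then has larger norm than all other terms on both sides, which is impossible. So $c=\max_ec_e$ has the stated property. The required lattice is spanned by all vectors $(t^c\cT)^ne$.

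(b) The factor $\varphi^i(\Phi)$ is invertible over the local ring of $D_j$ unless $0\le j-i\le m$. For $m\le j<n$, the remaining factors multiply to $\varphi^{j-m}(\Phi_{m+1})$. $\blacksquare$
\smallskip

We call $c$ the \emph{weight} of the orbit. Only finitely many orbits contain a divisor with $|\Phi|_D\ne0$, and we may assume that the periodic ones among them are fixed.

Along an orbit of weight zero, one can choose lattices which $\cT$ maps onto one another and almost all of which are standard. In case (a), use the lattice of the lemma and $\det\Phi=1$. In case (b), transport the standard lattice from one end of the orbit. Thus, on a curve on which all weights vanish, there is a $\cT$-invariant vector bundle $\cV$.

\paragraph{Biregular base.} Let $g$ be an automorphism of a smooth projective curve or surface. On a curve, all points have degree one. On a surface, we may assume that $g^*$ is a unipotent isometry of a Lorentzian lattice. Then $\deg g^j$ and $\deg D_j$ are positive polynomials in $j$ of degree $0$ or $2$.

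By Lemma \ref{lem orbit}, $h(\Phi_n)$ is a finite sum of non-negative contributions of the forms
$$
c\,n\deg D+O(1)\qquad\text{and}\qquad c\sum_{j=m}^{n-1}\deg D_j+O(\deg g^n).
$$
Together with \eqref{cocycle}, this proves the theorem in this case, and in particular whenever the base is a curve.

\paragraph{Base with linear growth.} By Theorem \ref{th conf}, there remains the case where $Y$ is a surface and $g$ preserves a fibration over a curve $B$ whose generic fibre is a conic $Q$ over $\bbL=\bbK(B)$. We write $\sigma$ also for $\varphi|_\bbL$. By the case just proved, $\deg g^n\asymp1$ or $\deg g^n\asymp n$. In the first case all weights of the cocycle of $g$ vanish. Then $g$ acts biregularly on the closure of $Q$ in $\bbP(\cV)$, hence on a smooth model, and we are in the previous case.

So let $\deg g^n\asymp n$. Then $h(\Phi_n)\lesssim\sum_{j<n}\deg g^j\lesssim n^2$. The map $g$ permutes the closed points of $Q$, that is, the horizontal prime divisors of $Y$. We show that $k=1$ if all their weights vanish, and that $k=2$ otherwise.
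\smallskip

\emph{Case 1: all horizontal weights vanish.} Let $\cV$ be an invariant bundle on $Q$. Twist it by a power of the tangent bundle so that it is globally generated. The operator $\cT$ acts on the sections by a matrix $\Psi$ over $\bbL$, and $h(\Psi_n)=O(n)$. Write a basis of sections as the rows of a matrix $R$, which has full column rank. Then $\varphi^n(R)\Phi_n$ is proportional to $\Psi_nR$. Hence $h(\Phi_n)=O(n)$, and $k=1$.
\smallskip

\emph{Case 2: an infinite horizontal orbit $(D_j)$ has positive weight.} The matrix of $g^j$ maps $Q$ onto $\sigma^j(Q)$. It maps three geometric points, one from each of $D_j,D_{j+1},D_{j+2}$, to points of bounded height. An isomorphism of conics is determined by three points and their images. Therefore
$$
j\asymp\deg g^j\lesssim\deg D_j+\deg D_{j+1}+\deg D_{j+2}\lesssim\deg D_j.
$$
Lemma \ref{lem orbit}\,(b) now gives $h(\Phi_n)\gtrsim n^2$.
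\smallskip

\emph{Case 3: a fixed horizontal divisor $D$ has weight $c>0$.} Replacing $B$ by the normalisation of $D$, we may assume that
$$
Y=B\times\bbP^1,\qquad D=\{y=\infty\},\qquad \varphi(y)=\mu y+\nu,\quad \mu,\nu\in\bbL.
$$
We may also assume that $c$ is an integer. Write $y_n=\varphi^n(y)=\mu_ny+\nu_n$. By Lemma \ref{lem orbit}\,(a), there is a matrix $G$ such that
$$
\Phi'=\varphi(G)\Phi G^{-1}=y^c\big(\Lambda+O(y^{-1})\big),\qquad
\Lambda_n=\sigma^{n-1}(\Lambda)\cdots\Lambda\ne0\ \text{ for all }n.
$$
Let $v_b$ be the valuation of the fibre over $b\in B$. The polar divisor of $\varphi^n(G)$ has degree $O(n)$. So it suffices to find a set of fibres over which the sum of the $|\Phi'_n|_{v_b}$ is $\gtrsim n^2$.

Put $m_n(b)=\max(0,-v_b(y_n))$. Since $\deg g^n\asymp n$, the sum $\sum_bm_n(b)$ is unbounded. For all but finitely many $b$, the function $\mu$ is a unit and $\nu$ is regular at $b$, and a step through such a point does not change $m_n$. At a fixed point with $\ord_b\mu\ge0$, the sequence $m_n(b)$ is bounded. This leaves two possibilities.

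(i) There is a fixed point $b$ with $\ord_b\mu=-e<0$. Then $\ord_b\mu_j=-je$ and $m_j(b)=je+O(1)$. Write $\Phi'=R(y)/q(y)$, where $q$ is a monic polynomial of degree $l$ and $R$ is a matrix polynomial with leading term $\Lambda y^{l+c}$. The product $\varphi^{n-1}(R)\cdots R$ has leading coefficient $\Lambda_n\prod_{j<n}\mu_j^{l+c}$, while $|\varphi^j(q)|_{v_b}\le lje+O(1)$. Hence
$$
|\Phi'_n|_{v_b}\ge ce\binom n2+|\Lambda_n|_b-O(n).
$$
The positive parts of the $|\Lambda_n|_{b'}$, $b'\in B$, sum to $O(n)$. As $\Lambda_n\ne0$, the product formula gives $|\Lambda_n|_b\ge-O(n)$. Thus $|\Phi'_n|_{v_b}\gtrsim n^2$ for large $n$.

(ii) There are an infinite orbit $b_j=g^{-j}(b_0)$ and numbers $m$ and $e>0$ such that $m_n(b_j)=e$ for $m\le j<n$. The images of the matrices $\sigma^{-1}(\Lambda)\cdots\sigma^{-n}(\Lambda)$ stabilise to a subspace $V\ne0$, and $\Lambda:V\to\sigma(V)$ is an isomorphism. It specialises to an isomorphism at all but finitely many points of $B$. Enlarging the interval $[0,m]$ and renumbering, we arrange the following for all $j\notin[0,m]$:
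\begin{itemize}
\item $\mu$ is a unit and $\nu$ is regular at $b_j$;
\item $\Phi'$ is invertible over the valuation ring of $v_{b_j}$;
\item $y^{-c}\Phi'$ is regular at $(b_j,\infty)$, and $\Lambda:V\to\sigma(V)$ is an isomorphism at $b_j$.
\end{itemize}
Let $v=v_{b_j}$ with $m\le j<n$. The product of the factors $\varphi^i(\Phi')$ with $i\le j$ is bounded at $v$ together with its inverse, uniformly in $j$. For $i>j$, the valuation $v\circ\varphi^i$ is centred at $(b_{j-i},\infty)$. So $\varphi^i(\Phi')$ is $y_i^c$ times an integral matrix whose reduction is given by $\Lambda(b_{j-i})$. The product of these reductions is non-zero. Therefore
$$
|\Phi'_n|_{v_{b_j}}\ge ce(n-j-1)-O(1),
$$
and the sum over $j$ is $\gtrsim n^2$. This completes the proof of Theorem \ref{th B}. $\blacksquare$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From a pencil of generalised Halphen surfaces to the exponents $2$, $3$}
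\label{sect C}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{theorem}\label{th C}
For a system of type {\rm (C)}, one has $\deg f^n\asymp n^2$ or $\deg f^n\asymp n^3$.
\end{theorem}

\paragraph{Reduction to the anticanonical class.} Take $X$ smooth, with a morphism to $B$ whose generic fibre is $S$. Put $\bbL=\bbK(B)$ and $\delta=-K_S$, and let $T$ be the action of $f$ on $\Pic S$. After passing to an iterate,
\begin{equation}\label{Jordan}
\beta=(T-1)H,\qquad (T-1)\beta=a\delta,\qquad a>0.
\end{equation}
For $L\in\Pic S$, choose an extension $\mathcal L$ to $X$ and put $h_L(n)=(f^n)^*\mathcal L\cdot H^2$.

A vertical divisor, on any model, lies between two fixed combinations of full fibres, and $f^*$ preserves the class of a fibre. Hence $h_L$ is well defined and additive in $L$ up to $O(1)$, and $h_L(n+1)=h_{TL}(n)+O(1)$. Since $h_H(n)=\deg f^n$, equation \eqref{Jordan} gives
\begin{equation}\label{second diff}
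\deg f^{n+2}-2\deg f^{n+1}+\deg f^n=a\,h_\delta(n)+O(1).
\end{equation}
Also $\deg f^n\gtrsim T^nH\cdot H\asymp n^2$. So $k=2$ if $h_\delta$ is bounded, and $k=3$ if $h_\delta(n)\asymp n$ for large $n$. We show that there is no other possibility. By the Riemann--Roch theorem, $\delta$ is effective.

\paragraph{The Halphen case.} Suppose that a multiple of $\delta$ moves. Since $\delta$ is nef and $\delta^2=0$, it is semi-ample. It defines an equivariant map from $X$ to a surface fibred in conics over $B$. For the induced system $g$ on this surface, $h_\delta(n)+O(1)\asymp\deg g^n$. By Theorem \ref{th B}, this is bounded or of order $n$.

\paragraph{The Painlev\'e case.} Otherwise $|-K_S|$ consists of one invariant divisor $D$. It is connected because $H^1(S,K_S)=0$. After a finite Galois extension of $\bbL$, the components of $D$, the singular points of $D_{\rm red}$ and the branches at these points are all rational. The smallest such extension is stable under $\varphi$. We may assume that $f$ fixes each of these objects. Then $\beta$ and $\delta$ have degree zero on every component of $D$.

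Let $\cD$ be the closure of $D$ in $X$. Then
$$
h_\delta(n)=\sum_E\deg(E)\,\ord_E\big((f^n)^*\cD\big)+O(1),
$$
and all terms of the sum are non-negative. Horizontal divisors $E$ contribute a constant.

Outside a finite set $\Sigma\subset B$, the fibres are smooth, and $f$ maps a neighbourhood of each fibre isomorphically onto a neighbourhood of its image, respecting $\cD$. As in Lemma \ref{lem orbit}\,(b), the fibres over an infinite orbit meeting $\Sigma$ contribute $cn+O(1)$, with $c\ge0$. We may assume that the periodic points of $\Sigma$ are fixed. The following lemma therefore finishes the proof of Theorem \ref{th C}.

\begin{lemma}\label{lem local}
If $E$ is a component of the fibre over a fixed point $b$, then the sequence $\ord_E((f^n)^*\cD)$ is either bounded or equal to $cn+O(1)$ with $c>0$.
\end{lemma}
{\bf Proof.} We work on the Berkovich space $S^{\rm an}$ over the completion of $\bbL$ at $b$. Its points are semi-valuations extending $\ord_b$, and $f$ acts on it. Put $\lambda(v)=v(\cD)$. We have to follow $\lambda$ along the orbit of the normalised valuation $\ord_E$.

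A \emph{model function} is a rational multiple of $v(\fa)-v(\fa')$, where $\fa,\fa'$ are ideal sheaves on $X$ cosupported over $b$. Equivalently, it is given by a vertical $\bbQ$-divisor on a higher model \cite[Section 2]{BFJ}. The same definition applies to curves. Model functions are bounded, and $\lambda\circ f-\lambda$ is one of them.
\smallskip

\emph{(i) A model function vanishing on $D^{\rm an}$ vanishes wherever $\lambda$ is large.} Let $I$ be the ideal of $\cD_{\rm red}$. By the valuative criterion, $\fa$ and $\fa'$ have the same integral closure modulo $I$. So each local generator $u$ of $\fa$ satisfies a relation
$$
u^l+c_1u^{l-1}+\ldots+c_l\in I,\qquad c_i\in(\fa')^i.
$$
When $v(I)>l\,v(\fa')$, this implies $v(u)\ge v(\fa')$. The claim follows by symmetry. The same argument applies to finitely many points on a curve in place of $D\subset S$.
\smallskip

\emph{(ii) Let $\psi$ be a model function on the normalisation $\widetilde D$ of $D_{\rm red}$, with equal values at all points over each singular point. Then $\psi$ extends to a model function on $S$.} Subtracting a model function of $S$, we may assume that these values are zero. Write a multiple of $\psi$ as $v(\fa)-v(\fa')$ on the normalisation of $\cD_{\rm red}$. Let $\fc$ be the conductor, and let $t$ be a uniformiser at $b$. By (i), $\psi$ vanishes wherever $v(\fc)$ is large. Hence, for large $l$,
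$$
v(\fa)-v(\fa')=v\big(\fa\fc+(t^l)\big)-v\big(\fa'\fc+(t^l)\big).
$$
The ideals on the right are defined on $\cD_{\rm red}$, so they lift to $X$.
\smallskip

\emph{(iii) Correction of $\lambda$.} Let $L\in\Pic S$ have degree zero on all components of $D$. On a regular model of each component of $\widetilde D$, Zariski's lemma gives a $\bbQ$-divisor supported over $b$ whose sum with $\mathcal L$ has degree zero on all curves over $b$. Its model function $\psi_L$ is unique up to a constant on each component.

Consider the graph $\mathcal G$ whose vertices are the components and the singular points of $D_{\rm red}$, and whose edges are the branches. The values of $\psi_L$ at the branches define a class $o(L)\in H^1(\mathcal G,\bbQ)$. It does not depend on the extension $\mathcal L$, even if this is chosen on a higher model, and it is additive in $L$. Moreover, $o(TL)=o(L)$, because $f$ preserves $\ord_b$ and fixes $\mathcal G$. Now \eqref{Jordan} gives
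$$
a\,o(\delta)=o(T\beta)-o(\beta)=0.
$$
Thus, for $\mathcal L=\mathcal O(\cD)$, the constants can be chosen so that $\psi_\delta$ satisfies the hypothesis of (ii). Let $\psi$ be an extension of it, and put $\lambda'=\lambda+\psi$.

By the uniqueness in Zariski's lemma, the model function $\lambda'\circ f-\lambda'$ is constant on each component of $\widetilde D$. As $D$ is connected, it equals a single constant $c$ on $D^{\rm an}$. By (i), there is $R$ such that
$$
\lambda'\circ f=\lambda'+c\qquad\text{on }\{\lambda'>R\}.
$$
Elsewhere the increments of $\lambda'$ are bounded. If $c\le0$, then $\lambda'$ is bounded along every forward orbit. If $c>0$, an orbit either stays in $\{\lambda'\le R\}$, or leaves this set and gains $c$ at every later step. Since $\lambda'-\lambda$ is bounded, the lemma follows. $\blacksquare$

\paragraph{End of the proof of Theorem \ref{th main}.} It remains to realise all exponents on $\bbP^3$.
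\begin{itemize}
\item The identity, $(x,y,z)\mapsto(x,xy,z)$ and $(x,y,z)\mapsto(x,xy,yz)$ have $k=0$, $1$ and $2$, respectively.
\item Let $g$ be a generic QRT map, and let $f(x,y,z)=(g(x,y),xz)$. On the elliptic surface of $g$, the curves $\{x=0\}$ and $\{x=\infty\}$ have the same class, which is not periodic. So they lie in two different infinite orbits. Each has positive weight and $\deg D_j\asymp j^2$. By Section \ref{sect B}, $k=3$.
\item Let $E$ be the elliptic curve with an automorphism of order six. The automorphism $(P_1,P_2,P_3)\mapsto(P_1,P_1+P_2,P_2+P_3)$ of $E^3$ has $k=4$. It descends to the quotient by the diagonal action of $\bbZ/6\bbZ$, which is rational \cite{OT}. $\blacksquare$
\end{itemize}

{\bf Remark.} The 3D Painlev\'e maps of \cite{AS} have type (C). There, $B$ is the double cover of the line of the pencil, and $S$ is a quadric blown up at eight points. Conversely, by Theorem \ref{th main}, an integrable map of a threefold which is neither confined nor linearisable must preserve a one-parameter family of generalised Halphen surfaces.

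%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We have determined all orders of degree growth of three-dimensional birational systems with zero entropy, autonomous or not, and related them to geometry. Quartic growth forces singularity confinement. Linear or cubic growth forces an invariant fibration with rational fibres.

Integrality of the exponent in dimension four and higher remains open. Our proof uses the dimension in two places: in Step 2 of Section \ref{sect conf}, where the base of the Mori fibre space is at most a surface, and in Sections \ref{sect B} and \ref{sect C}, which rely on the structure of systems of order at most two. It would also be interesting to decide whether $k=3$ can occur in the Painlev\'e case of Section \ref{sect C}.

\end{document}
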